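# One scalar control suffices for the three-dimensional Stokes system in generic domains, at the optimal cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in a generic smooth bounded domain of $\mathbb R^3$ the Stokes system is null controllable by one bounded scalar control. The control acts in a fixed direction, on an arbitrary set of positive measure. The cost is $e^{C/T}$, and this order is sharp. The best previous result needed two scalar controls on an open set. For $n-1$ controls we obtain the same bound in every smooth bounded domain of $\mathbb R^n$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded connected open set with $C^\infty$ boundary $\Gamma$ and outer normal $\nu$. Let $H$ and $V$ be the closures in $L^2$ and $H^1_0$ of the divergence-free test fields. Write $A$ for the Stokes operator and $\|\cdot\|$ for the $L^2(\Omega)$ norm. We consider
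$$u_t-\Delta u+\nabla p=F1_\omega,\qquad \operatorname{div}u=0,\qquad u|_\Gamma=0,\qquad u(0)=u_0\in H. \tag{1}$$

### Known results

Coron and Guerrero [CG] proved null controllability for $n=2,3$ with $n-1$ components of $F$. With all $n$ components, Chaves-Silva and Lebeau [CL] obtained the cost $Ce^{C/T}$; measurable sets $\omega$ are treated in [CSZ, LT].

The best result with fewer components is due to Chaves-Silva, Ferreira-Silva and Souza [CFS]. For $n=2,3$ and $\omega$ open, they obtain the cost $Ce^{C/T}$ with $n-1$ controls in $L^2$. They also announce controllability from measurable sets, without a cost estimate. Hernández-Santamaría [HS] extended their bound to the Boussinesq system, again with $n-1$ scalar controls.

For one component in dimension three, the positive linear results known to us concern only *approximate* controllability in *cylinders*: see Lions and Zuazua [LZ] and Díaz and Fursikov [DF]. Some restriction on the domain is necessary [LZ]. For example, with $\mathbf e=(0,0,1)$, a ball has eigenfunctions $a(|x|)\,\mathbf e\times x$, which no vertical force affects.

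Coron and Lissy [CoL] control the Navier–Stokes system locally with one component by exploiting the nonlinearity. Whether this can be done at cost $e^{C/T}$ is posed as an open problem in [CFS].

### New results

Fix any smooth bounded domain $\Omega_*\subset\mathbb R^3$. Let $\mathcal U\subset C^\infty(\partial\Omega_*;\mathbb R^3)$ be a small $C^1$-open neighbourhood of the inclusion. Each element of $\mathcal U$ is an embedding whose image bounds a domain. A property is *generic* if, for every $\Omega_*$, it holds on a residual, hence dense, subset of $\mathcal U$ in the $C^\infty$ topology.

**Theorem 1.** Let $n=3$.

(a) Suppose that $\Omega$ satisfies the geometric conditions (G1)–(G4) of Section 3. Let $\omega\subset\Omega$ have positive measure. There is $C=C(\Omega,\omega)$ such that, for all $T>0$ and $u_0\in H$, some control $F=(0,0,f)$ gives $u(T)=0$ and
$$\|f\|_{L^\infty((0,T)\times\omega)}\le Ce^{C/T}\|u_0\|.$$

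(b) Conditions (G1)–(G4) are generic.

(c) The order is sharp, even when $\omega=\Omega$. In every domain there are $u_0\in H$ and $c>0$ such that, for $T\le c$, every null control $(0,0,f)$ satisfies $\|f\|_{L^2}\ge e^{c/T}$.

The method also gives the following statement, which contains the main theorem of [CFS].

**Theorem 2.** Let $n\ge2$, let $\Omega$ be any smooth bounded domain, and let $\omega\subset\Omega$ have positive measure. Then (1) has null controls with $F_n=0$ and $\|F\|_{L^\infty}\le Ce^{C/T}\|u_0\|$.

For generic domains we also obtain the Navier–Stokes bound asked for in [CFS].

**Corollary 3.** Under the assumptions of Theorem 1(a), there is $C$ with the following property. If $0<T\le1$ and $\|u_0\|_V\le e^{-C/T}$, there is $f$ with $\|f\|_{L^\infty}\le e^{C/T}\|u_0\|_V$ for which the Navier–Stokes system with force $(0,0,f)1_\omega$ has a strong solution with $u(T)=0$.

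We do not classify the exceptional domains. In particular, (G2) excludes analytic boundaries.

**Plan.** Section 2 reduces the problem to a weak estimate for the waves $\cos(t\sqrt A)u$, observed on *all* of $\Omega$ with *any* finite loss of derivatives. Section 3 proves genericity. Section 4 shows that such a wave is smooth whenever its third component is smooth. Section 5 excludes eigenfunctions with vanishing third component. Section 6 concludes.

## 2. From waves to the Stokes system

Let $\Pi$ be a constant orthogonal projection of $\mathbb R^n$. We say that **(W)** holds if there are $T_0,N,C$ such that every finite sum $u$ of eigenfunctions satisfies
$$\|u\|\le C\|\Pi\cos(t\sqrt A)u\|_{H^N((-T_0,T_0)\times\Omega)}.$$

**Theorem 4.** If (W) holds and $|\omega|>0$, then for all $T>0$ and $z_0\in H$,
$$\|e^{-TA}z_0\|\le Ce^{C/T}\int_0^T\!\!\int_\omega|\Pi e^{-tA}z_0|\,dx\,dt. \tag{2}$$

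By the usual Hahn–Banach duality, (2) gives null controls with $F=\Pi F$ and $\|F\|_{L^\infty}\le Ce^{C/T}\|u_0\|$.

The proof uses the elliptic extension of [LR] and removes the pressure by applying $\Delta$, as in [CG, CFS]. The Carleman weight and the idea of localizing tangential frequencies come from [CL]. Stokes waves were used for cost estimates in [C].

For $\tau\ge1$, let $E_\tau$ be the span of the eigenfunctions with eigenvalue at most $\tau^2$, complexified when needed. Elliptic regularity and Sobolev embedding give
$$\|u\|_{H^k}\le C_k\tau^k\|u\|\quad(u\in E_\tau),\qquad \dim E_\tau\le C\tau^{2n}. \tag{3}$$
The pressure is harmonic, so $\Delta Au=-\Delta^2u$ on $E_\tau$. Bounds written $O(\tau^{-\infty})$ are uniform over normalized $u\in E_\tau$.

Near $\Gamma$ we use normal coordinates $(y,r)\in\Gamma\times[0,2r_1]$, where $r=\operatorname{dist}(x,\Gamma)$.

### 2.1. Two preliminary estimates

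We use the following propagation of smallness. It is the estimate of [V, AEWZ] combined with a chain of balls and interpolation.

**(P)** Let $\mathcal O$ be open and connected, $K\subset\mathcal O$ compact, and $\omega'\subset\mathcal O$ of positive measure. If $|\partial^\alpha h|\le B\,\alpha!\,R^{|\alpha|}$ on $\mathcal O$ for all $\alpha$, then
$$\|h\|_{C^k(K)}\le C\|h\|_{L^1(\omega')}^\theta B^{1-\theta},$$
with $C$ and $\theta\in(0,1)$ independent of $h$ and $B$.

**Lemma 5.** For each compact $K\subset\Omega$ there are $C$ and $\theta\in(0,1)$ such that
$$\sup_K|\Delta\Pi u|\le Ce^{C\tau}\|\Pi u\|_{L^1(\omega)}^\theta\|u\|^{1-\theta},\qquad u\in E_\tau.$$

*Proof.* The function $\Delta\cosh(s\sqrt A)u$ is harmonic in $(s,x)$ and bounded by $Ce^{C\tau}\|u\|$ for $|s|\le1$. Hence, on any $\mathcal O\Subset\Omega$, the function $\Delta u$ satisfies the hypothesis of (P) with $B=Ce^{C\tau}\|u\|$.

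So does $u$. Indeed, $u=-\Delta A^{-1}u+\nabla q$, where $A^{-1}u\in E_\tau$, $q$ is harmonic and $\|\nabla q\|\le C\|u\|$. Apply (P) to $\Pi u$. ∎

**Lemma 6.** There is $C_1=C_1(\Omega)$ such that, for normalized $u\in E_\tau$, the function $v=\Delta\Pi u$ satisfies
$$\|v(\cdot,r)\|_{H^2(\Gamma)}\le C_1\tau^2\|v(\cdot,r)\|_{L^2(\Gamma)}+O(\tau^{-\infty}),\qquad 0\le r\le r_1.$$

*Proof.* Let $Y$ be a smooth vector field on $\overline\Omega$ tangent to $\Gamma$, with flow $\Psi_s$. The maps
$$G_su=\det(D\Psi_s)(D\Psi_s)^{-1}u\circ\Psi_s$$
form a group preserving $D(A)$. Its generator $\mathcal L$ is a first-order differential operator.

The map $(u,p)\mapsto-\Delta u+\nabla p$ is an isomorphism $D(A)\times H^1/\mathbb R\to L^2$. Conjugate it by $G_s$ on vector fields and by $\Psi_s^*$ on pressures. The resulting isomorphisms are differential operators with coefficients smooth in $(s,x)$. The velocity parts $K_s:L^2\to H^2$ of their inverses are therefore smooth in $s$ in operator norm.

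Let $u$ be a normalized eigenfunction with eigenvalue $\mu\le\tau^2$. Then $U(s)=G_su$ satisfies $U=\mu K_sU$. Thus
$$U''=\mu B(s)U,$$
where $B(s)=\mathcal L^2K_s$ is a smooth family of bounded operators on $L^2$.

For operator-valued $b\in C_c^\infty(-1,1)$, put $I(b)=\int e^{-i\eta s}b(s)U(s)\,ds$. Let $|\eta|\ge C_0\tau$, where $C_0^2=1+2\sup_{|s|\le1}\|B(s)\|$, and set $c=b(\eta^2+\mu B)^{-1}$. Integration by parts gives
$$I(b)=I(c''-2i\eta c')=\eta^{-1}I(b_1),$$
where $b_1$ stays in a bounded subset of $C_c^\infty$. Iterating, $I(b)=O(|\eta|^{-\infty})$.

Now let $\beta$ be a cutoff supported in a fixed compact part of a boundary chart. Take $Y=\partial_{y_l}$ near that compact set. If $\chi$ has small support and integral one, the preceding bound applies to
$$\int e^{-i\eta_ls}\chi(s)(\beta u)\circ\Psi_s\,ds.$$
The Fourier transform in $y$ of this function, at $\eta=(\eta_1,\dots,\eta_{n-1})$, equals $\widehat{\beta u}(\eta,r)$. Choosing $l$ with $|\eta_l|$ maximal, we get
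$$\|\widehat{\beta u}(\eta,\cdot)\|_{L^2(dr)}=O(|\eta|^{-\infty})\qquad\text{for }|\eta|\ge C_0'\tau,$$
with $C_0'$ independent of $\beta$.

By (3), this bound extends to all normalized $u\in E_\tau$. By interpolation with (3), it holds for all $r$-derivatives, uniformly in $r$. It also holds for $\beta v$, which is a sum of terms $\partial^\alpha(\beta_\alpha\Pi u)$. Plancherel's theorem and a partition of unity finish the proof. ∎

### 2.2. Smallness up to the boundary

For $u\in E_\tau$ define
$$\mathcal N_\tau(u)=\sup_{k\ge0}\|\Pi(A/2\tau^2)^ku\|_{L^1(\omega)}.$$

**Lemma 7.** Given $T_0$, there is $M$ with the following property. If $u\in E_\tau$, $\|u\|=1$ and $\mathcal N_\tau(u)\le e^{-M\tau}$, then for every $N$,
$$\|\Pi\cos(t\sqrt A)u\|_{H^N((-T_0,T_0)\times\Omega)}=O(\tau^{-\infty}).$$

*Proof.* Put $w=\cos(t\sqrt A)u$, $v=\Delta\Pi w$ and $T_1=T_0+1$. Then $v_{tt}=\Delta v$.

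*Step 1: a bound on growth in the normal direction.* Let $\chi(t)=\exp(-1/(T_1^2-t^2))$ for $|t|<T_1$, extended by zero. Considering separately the regions where $(T_1^2-t^2)^{-2}$ is at most $\tau$ and greater than $\tau$, we find
$$|\chi^{(j)}|\le C\tau^j\chi+O(\tau^{-\infty}),\qquad j=1,2.$$
The time Fourier transform of $\chi^{(j)}v$ decays rapidly outside $[-2\tau,2\tau]$. Since $\chi v_{tt}=(\chi v)_{tt}-2(\chi'v)_t+\chi''v$, it follows that
$$|\chi v_{tt}|_r\le C\tau^2|\chi v|_r+O(\tau^{-\infty}).$$
Here $|\cdot|_r$ is the $L^2(\mathbb R\times\Gamma)$ norm at fixed $r$.

Put $\mathcal E(r)=\tau|\chi v|_r+|\chi\partial_rv|_r$. The wave equation and Lemma 6 give
$$|\mathcal E'(r)|\le C_2\tau\mathcal E(r)+O(\tau^{-\infty})\quad\text{for a.e. }r\in[0,r_1], \tag{4}$$
where $C_2$ depends only on $\Omega$ and $T_0$.

*Step 2: Gaussian decomposition.* For $|t|\le T_1$ and $|\sigma|\le2\tau$, define
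$$m(s,\varrho)=e^{(s+it)\varrho-(\varrho-\sigma)^2/\tau},\qquad U(s)=\tfrac12\big(m(s,\sqrt A)+m(s,-\sqrt A)\big)u,\qquad W=\Delta\Pi U.$$
The function $W$ is harmonic on $\mathbb R_s\times\Omega$. For real $\varrho$ we have $|m|\le e^{s\sigma+\tau s^2/4}$. Hence
$$|W|+|\nabla W|\le C\tau^be^{s\sigma+\tau s^2/4}. \tag{5}$$
The exponent $b$ depends only on $n$ and may increase from line to line.

For $|s|\le2$ and complex $|\varrho|\le2\tau$, we have $|m|\le e^{C\tau}$. Expand the even part of $m$ in powers of $\varrho^2$. Cauchy's estimates give $\|\Pi U(s)\|_{L^1(\omega)}\le2e^{C\tau}\mathcal N_\tau(u)$. By Lemma 5 and harmonicity, for each compact $K\subset\Omega$,
$$|W|+|\nabla W|\le Ce^{(C-\theta M)\tau}\quad\text{on }[-1,1]\times K, \tag{6}$$
with $C$ and $\theta$ independent of $M$.

*Step 3: decay away from the boundary.* Let $\varphi(s,r)=e^{D(r-s^2)}$. Since $r-s^2$ has no critical point, for $D$ large and fixed the classical interior Carleman estimate [LL, Section 3] gives
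$$\lambda^{3/2}\|e^{\lambda\varphi}h\|_{L^2}\le C\|e^{\lambda\varphi}\Delta_{s,x}h\|_{L^2}$$
for large $\lambda$ and all $h\in C_c^\infty(\{|s|<1,\ 0<r<r_1\})$. On this region $0<c_*\le\partial_r\varphi\le C_*$.

Fix $\delta\in(0,1/4)$ and $c_0>0$ with $\partial_s^2\varphi(s,0)\le-2c_0$ for $|s|\le2\delta$. Fix $r_0\in(0,r_1)$ with $C_*r_0\le c_0\delta^2/8$. Take $\lambda=R\tau$, where
$$c_*R\ge C_2+1,\qquad c_0\delta R\ge2.$$
There is $s_0$ with $|s_0|\le\delta/2$ and $\lambda\partial_s\varphi(s_0,0)=-\sigma$. Set
$$\Phi(s,r)=\lambda\big(\varphi(s+s_0,r)-\varphi(s_0,0)\big).$$
For $|s|\le\delta$ we have $\Phi\le-\sigma s-c_0\lambda s^2+C_*\lambda r$. Also $\Phi(0,r)\ge c_*\lambda r$. By (5),
$$e^\Phi(|W|+|\nabla W|)\le C\tau^be^{-c_0\lambda s^2/2+C_*\lambda r}. \tag{7}$$

Choose a cutoff $\beta$ supported in $\{|s|<\delta,\ 1/\lambda<r<r_0\}$ and equal to one on $\{|s|\le\delta/2,\ 2/\lambda\le r\le r_0/2\}$. Its derivatives of order at most two can be taken $O(\lambda^2)$.

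Where $|s|\ge\delta/2$ or $r\le2/\lambda$, (7) gives $e^\Phi|\Delta_{s,x}(\beta W)|\le C\tau^b$. Where $r\ge r_0/2$, the same bound follows from (6), once $M$ is fixed large enough. We also take $M$ so large that the right side of (6) is at most $Ce^{-\tau}$ for $K=\{r\ge r_0/4\}$.

The Carleman estimate, translated by $s_0$, now gives $\|e^\Phi\beta W\|_{L^2}\le C\tau^b$. On balls of radius $1/\lambda$ the weight $\Phi$ varies by $O(1)$. Interior estimates for harmonic functions therefore give
$$|W(0,x)|+|\nabla W(0,x)|\le C\tau^b\big(e^{-c_*R\tau r}+e^{-\tau}\big),\qquad r\ge3/\lambda.$$

For real $|\varrho|\le\tau$,
$$(\pi\tau)^{-1/2}\int_{-2\tau}^{2\tau}m(0,\varrho)\,d\sigma=e^{it\varrho}+O(e^{-\tau}).$$
Integrating in $\sigma$ and using (3), we obtain
$$|v|+|\nabla_xv|\le C\tau^b\big(e^{-(C_2+1)\tau r}+e^{-\tau}\big),\qquad |t|\le T_1,\quad r\ge3/\lambda. \tag{8}$$

*Step 4: conclusion.* Fix any $L\ge1$ and put $r_\tau=L\tau^{-1}\log\tau$. By (4), Gronwall's lemma and (8), for $r\le r_\tau$,
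$$\mathcal E(r)\le\tau^{C_2L}\big(\mathcal E(r_\tau)+O(\tau^{-\infty})\big)\le C_L\tau^{b-L}.$$
The region $r\ge r_\tau$ is covered by (8). Since $L$ is arbitrary, $v=O(\tau^{-\infty})$ in $L^2((-T_0,T_0)\times\Omega)$.

The same holds for $\Pi w$, because $\Delta\Pi w=v$ and $\Pi w|_\Gamma=0$. Interpolation with (3) gives the bound in $H^N$. ∎

### 2.3. Proof of Theorem 4

Let $u\in E_\tau$ be normalized, with $\tau$ large. Lemma 7 and (W) imply $\mathcal N_\tau(u)\ge e^{-M\tau}$. The $k$-th term in $\mathcal N_\tau(u)$ is at most $C2^{-k}$. So the supremum is attained at some $k\le L\tau$, for a fixed $L\ge1$.

The $L^1(\omega)$-valued entire function $Z(\zeta)=\Pi e^{-\zeta A/\tau}u$ has norm at most $Ce^{\tau|\zeta|}$. Let $\varepsilon=\int_0^1\|Z(\zeta)\|_{L^1(\omega)}\,d\zeta$. Compose $Z$ with any linear functional of norm one, and apply (P) in one variable followed by the two-constants theorem. This gives
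$$\sup_{|\zeta|\le1}\|Z(\zeta)\|_{L^1(\omega)}\le Ce^{C\tau}\varepsilon^\theta.$$
By Cauchy's estimates,
$$e^{-M\tau}\le\mathcal N_\tau(u)\le k!\,\tau^{-k}Ce^{C\tau}\varepsilon^\theta\le L^{L\tau}Ce^{C\tau}\varepsilon^\theta.$$
Hence there is $M_1$ such that, for large $\tau$,
$$\|u\|\le e^{M_1\tau}\int_0^{1/\tau}\|\Pi e^{-tA}u\|_{L^1(\omega)}\,dt,\qquad u\in E_\tau. \tag{9}$$

We finish with Miller's telescoping argument [Mi]. Let $z(t)=e^{-tA}z_0$. Fix $R\ge2$ with $R^2/2\ge2M_1R+1$, and put $B=M_1R$ and $\tau=R/T$.

Apply (9) to the projection of $z(T/2)$ onto $E_\tau$. For $t\ge T/2$, the part of $z(t)$ orthogonal to $E_\tau$ has norm at most $e^{-R^2/(2T)}\|z_0\|$. For small $T$ we obtain
$$e^{-B/T}\|z(T)\|-e^{-2B/T}\|z(0)\|\le\int_0^T\|\Pi z\|_{L^1(\omega)}\,dt.$$
Apply this inequality on each interval $[2^{-j-1}T,2^{-j}T]$, $j\ge0$, and sum. The left sides telescope to $e^{-2B/T}\|z(T)\|$. This proves (2) for small $T$. Larger $T$ follow because the semigroup is contractive. ∎

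**Proof of Theorem 2.** Let $\Pi$ delete the last component. For $u\in V$, Poincaré's inequality in $x_n$ and $\operatorname{div}u=0$ give
$$\|u_n\|\le C\|\partial_nu_n\|\le C\|\Pi u\|_{H^1}.$$
The trace theorem at $t=0$ then gives (W) with $N=2$. Apply Theorem 4. ∎

## 3. The geometric conditions

From now on $n=3$, and "vertical" means parallel to $\mathbf e$. Define
$$S=\{x\in\Gamma:\nu_3=0\},\qquad \mathcal P=\{x\in\Gamma:\nu=\pm\mathbf e\},\qquad \Gamma_0=\Gamma\setminus(S\cup\mathcal P),$$
and the tangent fields
$$X=\mathbf e\times\nu,\qquad \mathbf e^T=\mathbf e-\nu_3\nu.$$
A *horizontal arc* is a nontrivial piece of an integral curve of $X$ in $\Gamma\setminus\mathcal P$, that is, of a level curve of $x_3$.

An open half-line with direction $\xi$ is *clear* if, at every point where it meets $\Gamma$, both $\nu_3\ne0$ and $\xi\cdot X\ne0$. When $\kappa\in\mathbb R$ and $|\kappa\mathbf e^T(x)|<1$, put
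$$\xi_\kappa(x)=\kappa\mathbf e^T-\sqrt{1-|\kappa\mathbf e^T|^2}\;\nu.$$

The conditions are as follows.

- **(G1)** Zero is a regular value of $\nu_3$. The set $\mathcal P$ is finite, and no two of its points lie on one vertical line.
- **(G2)** No horizontal arc is a real-analytic curve, and $\nu_3$ is constant on no horizontal arc.
- **(G3)** Let $\kappa\in\mathbb R$, and let $\mathcal A\subset\Gamma_0$ be a horizontal arc on which $\xi_\kappa$ is defined and nowhere vertical. Then $\{x+s\xi_\kappa(x):s>0\}$ is clear for some $x\in\mathcal A$.
- **(G4)** There is no nontrivial horizontal segment with endpoints in $S\cup\mathcal P$ such that, at each endpoint, either the segment is tangent to $\Gamma$, or it is transversal and its specularly reflected open half-line meets $S\cup\mathcal P$.

By (G1), $\Gamma_0$ is dense in $\Gamma$. By (G2), every horizontal arc has a subarc in $\Gamma_0$.

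**Proof of Theorem 1(b).** The map sending the 1-jet of an immersion to its point and normal $(x,\nu)\in\mathbb R^3\times\mathbb S^2$ is a submersion. A semialgebraic set is a finite union of submanifolds. So the multijet transversality theorem [GG, Theorem II.4.13] gives:

> If $\mathcal W\subset(\mathbb R^3\times\mathbb S^2)^m$ is semialgebraic and $\dim\mathcal W<3m$, then generically no $m$ distinct points $a_i\in\Gamma$ satisfy $(a_i,\nu(a_i))_{i\le m}\in\mathcal W$.

Indeed, the codimension of $\mathcal W$ exceeds $2m=\dim\Gamma^m$. We may exclude countably many such sets at once.

Call a point *rational* if its first or second coordinate is rational. Every horizontal arc contains infinitely many rational points. In the counts below the rational coordinates are fixed, which involves countably many choices.

*(G1).* The first two assertions follow from transversality of the Gauss map to the equator and the poles. Two points of $\mathcal P$ on a vertical line form a family of dimension $4<6$.

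*(G2).* Three rational points with the same height and the same $\nu_3$ form a family of dimension at most $2+3\cdot2=8<9$. This proves the second assertion.

For the first, fix a closed box with rational vertices. Consider the open set of embeddings for which, in this box, $\Gamma$ is a graph $x_1=\gamma(x_2,x_3)$ with $\nu_1\ne0$ that avoids the two faces normal to the $x_1$-axis. For an integer $M$, consider the condition that at some point
$$|\partial_2^k\gamma|\le M^{k+1}k!\quad\text{for all }k.$$
This condition is relatively closed. It also has empty interior. To see this, add $N^{-l}\sin(Nx_2)$ to $x_1$. As $N\to\infty$, the perturbation tends to zero in $C^{l-1}$, while $|\partial_2^{l+1}\gamma|+|\partial_2^{l+2}\gamma|$ tends uniformly to infinity. Every surface with an analytic horizontal arc belongs to one of these countably many nowhere dense sets, possibly after exchanging $x_1$ and $x_2$.

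*(G3).* Suppose the condition fails for $\mathcal A$ and $\kappa$. For each rational $x\in\mathcal A$, choose a point $y(x)\in\Gamma$ on its half-line at which $\nu_3=0$ or $\xi_\kappa(x)\cdot X=0$. Since $\xi_\kappa(x)$ is not vertical, this confines $\nu(y(x))$ to two great circles. The half-lines leave $\Gamma$ transversally, so after shortening $\mathcal A$ we have $y(x)\notin\mathcal A$.

If $y$ takes at least three values, we obtain six distinct points. The height and $\kappa$ contribute two parameters. Each pair contributes at most five: one for $x$, two for $\nu(x)$, one for $y$ and one for $\nu(y)$. The total is $17<18$.

Otherwise, five rational points share the same $y$. Since $\xi_\kappa(x)\cdot X(x)=0$, each $\nu(x)$ is orthogonal to the nonzero vector $(y-x)\times\mathbf e$. The height and $y$ contribute four parameters, and each $(x,\nu(x))$ contributes two. The total is $14<15$.

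*(G4).* A forbidden configuration consists of the two endpoints and at most two further points of $S\cup\mathcal P$. Let $m$ be the number of distinct points. They lie in one horizontal plane, so their positions contribute at most $1+2m$ parameters.

The positions determine the normal at each endpoint up to finitely many choices. It is vertical, or horizontal and perpendicular to the segment, or fixed by the reflection law. Each remaining normal contributes at most one parameter. The total is at most $1+2m+(m-2)<3m$. ∎

## 4. One smooth component forces smoothness

**Proposition 8.** Assume (G1)–(G4). Let $u\in D(A^5)$ be real and let $w=\cos(t\sqrt A)u$. If $w_3\in C^\infty(\mathbb R\times\overline\Omega)$, then $w\in C^\infty(\mathbb R\times\overline\Omega)$.

### 4.1. Facts about the scalar wave equation

Write $\Box=\partial_t^2-\Delta$. The sign $\equiv$ means equality modulo functions smooth in $(t,x)$ up to the boundary. The wave front set of a vector is the union of those of its components.

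A boundary covector $(t,x,\sigma,\eta)$, with $\eta\in T_x\Gamma$, is hyperbolic, glancing or elliptic according as $|\eta|$ is less than, equal to or greater than $|\sigma|$. Two half-bicharacteristics end at a hyperbolic covector. They lie over the half-lines from $x$ with directions
$$\pm\eta/\sigma-\sqrt{1-|\eta/\sigma|^2}\;\nu.$$

Let $v$ be $C^2$ up to the boundary, with $\Box v\equiv0$. We use four standard facts, all of which also hold locally.

**(F1)** Let $\tilde v$ be the extension of $v$ by zero. Then $WF(\tilde v)$ is invariant along a straight null bicharacteristic in $\mathbb R^{1+3}$, as long as its restrictions to $\mathbb R\times\Gamma$ avoid $WF(v|_\Gamma)\cup WF(\partial_\nu v)$.

Indeed, $\Box\tilde v$ is the zero extension of a smooth function plus a single and a double layer. It is microlocally smooth at these covectors, so Hörmander's propagation theorem [H, Theorem 26.1.1] applies.

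**(F2)** If $v$ is microlocally smooth on both half-bicharacteristics at a hyperbolic covector, then $v|_\Gamma$ and $\partial_\nu v$ are microlocally smooth at that covector [T].

**(F3)** Suppose $v|_\Gamma=0$. The boundary wave front set $WF_b(v)$ equals $WF(v)$ in the interior and contains $WF(\partial_\nu v)$. If it is empty, $v$ is smooth up to the boundary. By the Melrose–Sjöstrand theorem, it contains no elliptic covector and is a union of generalized bicharacteristics [MS; H, Sections 24.3 and 24.5].

These curves reflect specularly at hyperbolic points. At all other times their projection $x(t)$ is twice differentiable and has unit speed. At such times $\ddot x=0$, except at strictly gliding boundary points, where $\ddot x$ is parallel to $\nu$.

**(F4)** If $v|_\Gamma=0$, every hyperbolic or strictly gliding point of $WF_b(v)$ belongs to $WF(\partial_\nu v)$. This is the lifting lemma at nondiffractive points [AM; BLR, Section 2].

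### 4.2. Proof of Proposition 8

By Sobolev embedding, $w\in C^8(\mathbb R\times\overline\Omega)$. It satisfies
$$\Box w=-\nabla p,\qquad \operatorname{div}w=0,\qquad \Delta p=0,\qquad w|_\Gamma=0.$$
The hypothesis gives $\partial_3p\equiv0$. Thus $\zeta=\operatorname{curl}w$ satisfies $\Box\zeta=0$, and $\Box\partial_3w\equiv0$.

On $\mathbb R\times\Gamma$ put
$$g=\partial_\nu w,\qquad J=\nabla p|_\Gamma=\Delta w|_\Gamma=-\operatorname{curl}\zeta|_\Gamma.$$
The traces of all derivatives of $w$ of order at most two are tangential differential expressions in $g$ and $J$. In particular, this holds for the Cauchy data of $\zeta$ and $\partial_3w$.

**Step 1: two boundary equations.** On $\Gamma$ we have $g\cdot\nu=0$ and $\zeta=\nu\times g$. The identity $\nu\cdot\operatorname{curl}\zeta=\operatorname{div}_\Gamma(\zeta\times\nu)$ gives
$$\partial_\nu p=-\operatorname{div}_\Gamma g. \tag{10}$$
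Since $g_3\equiv0$, away from $\mathcal P$ we can write $g\equiv aX$ with a scalar function $a$. As $\operatorname{div}_\Gamma X=0$,
$$Xa\equiv-\nu\cdot J. \tag{11}$$

Next, $G=(\partial_1-i\partial_2)p$ satisfies $\partial_3G\equiv0$ and $(\partial_1+i\partial_2)G=-\partial_3^2p\equiv0$. The complex vector field
$$\nu_3(\partial_1+i\partial_2)-(\nu_1+i\nu_2)\partial_3$$
is tangent to $\Gamma$ and annihilates $G|_\Gamma$ modulo smooth functions. Its symbol vanishes exactly when $\nu_3\eta=\eta_3\nu$. Since $\eta\perp\nu$ and $p$ is real,
$$WF(J)\subset\{\eta=0\}\cup\{\nu_3=\eta_3=0\}. \tag{12}$$

By (11) and (12), both $WF(g)$ and $WF(J)$ lie in $\{\nu_3=0\}\cup\{\eta\cdot X=0\}$. The extension $\tilde\zeta$ vanishes far from $\Omega$. By (F1), it is therefore microlocally smooth along every null bicharacteristic over a clear half-line. Also $\Delta w=-\operatorname{curl}\zeta$, and $\Delta$ is elliptic at null covectors. We conclude:

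**(∗)** Over $\Omega$, both $\zeta$ and $w$ are microlocally smooth along every null bicharacteristic lying over a clear half-line.

**Step 2: $\nabla p$ is smooth on $\mathbb R\times(\overline\Omega\setminus S)$.** By (G3) with $\kappa=0$, the inward normal half-line at some $x\in\Gamma_0$ is clear. By (∗) and (F2) applied to $\zeta$, the trace $J$ is microlocally smooth at $(t,x,\sigma,0)$ for all $t$ and all $\sigma\ne0$. With (12), this shows that $J$ is smooth near $\mathbb R\times\{x\}$.

Fix $\chi\in C_c^\infty(\mathbb R)$. Integrating $\partial_3\nabla p\equiv0$ vertically from $\Gamma$ shows that $\chi(t)\nabla p$ is smooth on $\mathbb R\times B$ for some ball $B\Subset\Omega$. Its time Fourier transform is harmonic in $x$, uniformly bounded in $\Omega$, and rapidly decreasing in $\sigma$ on a smaller ball. By (P), it decreases rapidly on every compact subset of $\Omega$, with all its $x$-derivatives.

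Hence $\nabla p$ is smooth in $\mathbb R\times\Omega$. A second vertical integration gives smoothness up to $\Gamma\setminus S$.

**Step 3: $g$ is smooth over $\Gamma_0$.** Away from $S$ we now have $\Box w\equiv0$, so (F3) applies to $w$. Over $\Gamma_0$, equation (11) becomes $Xa\equiv0$. Locally, therefore, $a\equiv a_0(t,x_3)$ for some function $a_0$.

Suppose $WF(g)$ has a point over $\Gamma_0$. It is not elliptic, so $\sigma\ne0$. The form of $a$ shows that $WF(g)$ contains all the covectors
$$(t,x,\sigma,\kappa\sigma\mathbf e^T(x)),\qquad x\in\mathcal A,$$
for fixed $t,\sigma,\kappa$ and some horizontal arc $\mathcal A\subset\Gamma_0$.

None of these is elliptic, so $|\kappa\mathbf e^T|\le1$ on $\mathcal A$. By (G2), $|\mathbf e^T|^2=1-\nu_3^2$ is not constant on $\mathcal A$. Thus the inequality is strict on a subarc. There, by (F3), $w$ is singular along half-bicharacteristics over both directions $\xi_\kappa$ and $\xi_{-\kappa}$.

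The sum of these directions is a nonzero multiple of $\nu$. So on a smaller arc one of them is nowhere vertical. This contradicts (G3) and (∗), and proves the claim.

We also obtain
$$WF(g)\subset\{\nu_3=\eta_3=0\}\quad\text{over }\Gamma\setminus\mathcal P. \tag{13}$$
Indeed, a singular covector over $S$ with $\eta_3\ne0$ lies outside $WF(J)$ by (12). By (11), the singularity would propagate along a short integral curve of $X$. This horizontal arc meets $\Gamma_0$, which is impossible.

**Step 4: a scalar Dirichlet problem near $S$.** Fix $x^0\in S$. After a rotation about $\mathbf e$, locally $\Omega=\{x_1>\gamma(x_2,x_3)\}$. Work in a small box in the coordinates $(x_1-\gamma,x_2,x_3)$, and define
$$\phi(t,x)=\int_{\gamma(x_2,x_3)}^{x_1}\partial_3w_2(t,s,x_2,x_3)\,ds=\partial_3\int_{\gamma(x_2,x_3)}^{x_1}w_2(t,s,x_2,x_3)\,ds.$$
Using $w|_\Gamma=0$, $\operatorname{div}w=0$ and $w_3\equiv0$, we get
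$$\partial_3w\equiv(-\partial_2\phi,\partial_1\phi,0),\qquad \phi|_\Gamma=0,\qquad \nu_1\partial_\nu\phi=\nu_3g_2. \tag{14}$$
Hence $\partial_1\Box\phi\equiv\partial_2\Box\phi\equiv0$.

The field $\partial_1$ is transversal to $\Gamma$, and $\partial_1\phi=\partial_3w_2$. So $\Box\phi|_\Gamma$ is a tangential differential expression in $g$ and $J$, and it is smooth over $\Gamma_0$. The horizontal arc through $x^0$ meets $\Gamma_0$ inside the box. Integrating horizontally from there and shrinking the box, we obtain
$$\Box\phi\equiv0.$$
By (14), $WF(\phi)$ and $WF(\partial_3w)$ agree at interior null covectors with horizontal direction.

**Step 5: $\partial_3w$ has no interior singularity at a null covector with horizontal direction.** Suppose it has one. Its Cauchy data are smooth over $\Gamma_0$. By (F1), the singularity of its zero extension propagates along a straight line, in both directions, until the line meets $S\cup\mathcal P$. This must happen because $\Omega$ is bounded. We obtain a horizontal segment in $\overline\Omega$ with endpoints in $S\cup\mathcal P$.

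Suppose the segment is transversal to $\Gamma$ at an endpoint. That endpoint lies in $S$, and the corresponding $\phi$ is singular along the segment. By (F3), $\phi$ is singular along the reflected ray, which is also horizontal. Hence so is $\partial_3w$. By the preceding paragraph, the reflected half-line meets $S\cup\mathcal P$.

The segment therefore contradicts (G4).

**Step 6: $g$ is smooth near $S$.** By (13) and (14),
$$WF(\partial_\nu\phi)\subset\{\nu_3=\eta_3=0\}.$$
A hyperbolic point of $WF_b(\phi)$ would lie in this set by (F4). It would produce a horizontal singular ray in the interior, contrary to Step 5. So $WF_b(\phi)$ has no hyperbolic points.

Suppose $WF(\partial_\nu\phi)$ contains a glancing point. Let $x(t)$ be the projection of a short generalized bicharacteristic in $WF_b(\phi)$ through it. At that point $\dot x_3=0$. By (F4), all strictly gliding points of the curve lie over $S$, where $\nu$ is horizontal. So $\ddot x_3=0$ throughout, and the curve is horizontal.

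By Step 5 the curve cannot enter $\Omega$, so it is a horizontal arc. On a subarc in $\Gamma_0$ there are no strictly gliding points. That subarc is straight, hence analytic, contrary to (G2).

Thus $\partial_\nu\phi$ is smooth, and so is $\nu_3g_2$. The function $g_2$ is continuous, and $\nu_3$ vanishes simply by (G1). Hence $g_2$ is smooth. Since $g\cdot\nu=0$, $\nu_1\ne0$ and $g_3\equiv0$, all of $g$ is smooth near $S$.

**Step 7: conclusion.** By (10) and Steps 2 and 6, $\partial_\nu p$ is smooth on all of $\mathbb R\times\Gamma$. Regularity for the Neumann problem gives $\nabla p\equiv0$. Therefore $\Box w\equiv0$ globally, and $WF(g)$ lies over the finite set $\mathcal P$.

If $w$ were not smooth, (F3) and (F4) would give a ray, defined for all times, that is straight except for reflections at points of $\mathcal P$. These reflections preserve the horizontal velocity. Since $\Omega$ is bounded, that velocity is zero. The ray then joins two points of $\mathcal P$ on a vertical line, contrary to (G1). ∎

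## 5. Eigenfunctions

**Proposition 9.** Under (G1) and (G2), no nonzero Stokes eigenfunction has $u_3=0$ in $\Omega$.

We use the partial hodograph–Legendre transform of [KN] and the parameter method of [An]. The equation contains an unknown smooth function of the height, so we prove analyticity only in a horizontal direction.

*Proof.* Suppose $u\ne0$ is real, $-\Delta u+\nabla p=\mu u$, and $u_3=0$. Then $\partial_3p=0$.

The trace $g=\partial_\nu u$ is not identically zero. Otherwise (10) would give $\nabla p=0$. The zero extension of $u$ would then be a compactly supported solution of $(\Delta+\mu)u=0$, and would vanish.

Choose $x^0\in\Gamma_0$ with $g(x^0)\ne0$. After a rotation about $\mathbf e$, write $\Omega=\{x_1>\gamma(x_2,x_3)\}$ near $x^0$. The function $\psi=\int_\gamma^{x_1}u_2\,ds$ satisfies
$$u=(-\psi_2,\psi_1,0),\qquad \psi=|\nabla\psi|=0\quad\text{on }\Gamma,$$
where subscripts on scalar functions denote derivatives.

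Since $\nu_3(x^0)\ne0$, the pressure is locally a harmonic function of $(x_1,x_2)$ on a full neighbourhood of $(x_1^0,x_2^0)$. Choose an analytic function $h$ there with $h_1=p_2$ and $h_2=-p_1$. Then
$$(\Delta+\mu)\psi=h(x_1,x_2)+c(x_3)$$
for some smooth function $c$.

We have $g_2(x^0)\ne0$, because $g_3=0$, $g\cdot\nu=0$ and $\nu_1\ne0$. After changing the sign of $u$ if necessary, $\psi_{11}(x^0)=\nu_1g_2>0$. Introduce
$$y=(\psi_1,x_2,x_3),\qquad v(y)=x_1y_1-\psi(x).$$
Near the image $y^0$ of $x^0$, the function $v$ is smooth on $\{y_1\ge0\}$. On $\{y_1=0\}$ it satisfies $v=0$ and $v_1=\gamma$. Its equation is
$$\mathcal G(v):=\frac{1+v_{12}^2+v_{13}^2}{v_{11}}-v_{22}-v_{33}+\mu(y_1v_1-v)-h(v_1,y_2)=c(y_3).$$
The linearization is elliptic, with principal symbol
$$\frac{\xi_1^2}{v_{11}^2}+\sum_{j=2,3}\Big(\xi_j-\frac{v_{1j}}{v_{11}}\xi_1\Big)^2.$$

Choose a small smooth domain $D\subset\{y_1>0\}$ whose boundary contains a flat neighbourhood of $y^0$. Let $\mathcal B$ be the space of functions in $C^{2,\alpha}(\overline D)$ that vanish on $\partial D$, with $0<\alpha<1$. By the maximum principle in small domains and Schauder theory, $\mathcal G'(v):\mathcal B\to C^\alpha(\overline D)$ is an isomorphism.

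Let $\chi$ be a cutoff equal to one near $y^0$, whose support meets $\partial D$ only inside the flat part. For small $s$, the map
$$\Theta_s(y)=(y_1,\,y_2+s\chi(y),\,y_3)$$
is a diffeomorphism of $\overline D$, and $v^s=v\circ\Theta_s$ belongs to $v+\mathcal B$. Define
$$\mathcal F(s,z)=\mathcal G(z\circ\Theta_s^{-1})\circ\Theta_s-c(y_3).$$
Since $\Theta_s$ preserves $y_3$, we have $\mathcal F(s,v^s)=0$.

By the chain rule, the first term of $\mathcal F$ is an analytic function of $s$, $y$ and the derivatives of $z$ and $\chi$ of order at most two. Hence $\mathcal F:\mathbb R\times(v+\mathcal B)\to C^\alpha$ is analytic near $(0,v)$. The curve $s\mapsto v^s$ is continuous, so the analytic implicit function theorem shows that it is analytic. In particular,
$$s\longmapsto\partial_1v^s(y^0)=\gamma(x_2^0+s,x_3^0)$$
is analytic. This contradicts (G2). ∎

## 6. Proofs of the main results

**Proof of Theorem 1(a).** We prove (W) for the projection onto $\mathbf e$, by the closed graph and compactness argument of [BLR]. Write $w[u]=\cos(t\sqrt A)u$ and
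$$q_k(u)=\|w[u]_3\|_{H^k((-k,k)\times\Omega)}.$$
The set of $u\in D(A^5)$ with $q_k(u)<\infty$ for all $k$ is a Fréchet space, with the seminorms $\|A^5u\|$ and $q_k(u)$.

By Proposition 8, for $u$ in this space the map $t\mapsto w[u](t)\in H$ is smooth. Differentiating twelve times at $t=0$ shows that $u\in D(A^6)$. The closed graph theorem gives $k_0$ and $C$ such that
$$\|A^6u\|\le C\big(\|A^5u\|+q_{k_0}(u)\big). \tag{15}$$

If (W) failed, there would be finite sums of eigenfunctions $u^k$ with $\|A^5u^k\|=1$ and $q_k(u^k)\to0$. By (15) and compactness, a subsequence converges in $D(A^5)$ to some $u\ne0$. This limit satisfies $w[u]_3=0$ for all $t$.

For each eigenvalue $\mu$, multiply this identity by $\cos(t\sqrt\mu)$ and average over long time intervals. It follows that the projection of $u$ onto each eigenspace has zero third component. Proposition 9 gives $u=0$, a contradiction.

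Thus (W) holds, and Theorem 4 applies. ∎

**Proof of Theorem 1(c).** Take a nonzero $\psi_0\in C_c^\infty(\Omega)$, and $\chi\in C_c^\infty(\Omega)$ equal to one near its support. Using the heat semigroup of $\mathbb R^3$, set
$$u_0=\operatorname{curl}(\psi_0\mathbf e)\ne0,\qquad \bar z=\operatorname{curl}\big(\chi\,(e^{t\Delta}\psi_0)\,\mathbf e\big).$$
Then $\bar z(t)\in D(A)$, $\bar z(0)=u_0$ and $\bar z_3=0$. Gaussian bounds give $\|(\partial_t-\Delta)\bar z\|\le Ce^{-c/t}$. By Duhamel's formula, $z=e^{-tA}u_0$ satisfies
$$\|z_3\|_{L^2((0,T)\times\Omega)}\le Ce^{-c/T},\qquad T\le1.$$
Any null control satisfies
$$(u_0,e^{-TA}u_0)=-\int_0^T\!\!\int_\omega f(t)\,z_3(T-t)\,dx\,dt.$$
The left side tends to $\|u_0\|^2$ as $T\to0$. The claim follows after decreasing $c$. ∎

**Proof of Corollary 3.** We use the time-iteration form [Ma] of the source term method [LTT]. On an interval of length $\ell\le1$, let $\mathcal X=C([0,\ell];V)\cap L^2(0,\ell;D(A))$. Uniformly in $\ell$, the Stokes solution map is bounded from $V\times L^2L^2$ to $\mathcal X$, and
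$$\|(u\cdot\nabla)v\|_{L^2L^2}\le C\|u\|_{\mathcal X}\|v\|_{\mathcal X}.$$

Apply the linear null control of Theorem 1(a) to the nonlinear system. The contraction principle gives a constant $B$ with the following property. If $a=\|u(0)\|_V$ satisfies $e^{B/\ell}a\le1$, a strong solution exists on the interval, and
$$\|f\|_{L^\infty}+\|u\|_{\mathcal X}\le e^{B/\ell}a,\qquad \|u(\ell)\|_V\le(e^{B/\ell}a)^2.$$

Repeat this on consecutive intervals of lengths $\ell_j=\frac T3(\frac23)^j$, $j\ge0$, whose sum is $T$. Let $a_j$ be the $V$-norm at the start of the $j$-th interval, and put $b_j=e^{4B/\ell_j}a_j$. As long as $b_j\le1$, the step applies and gives $b_{j+1}\le b_j^2$.

If $b_0=e^{12B/T}\|u_0\|_V\le1/2$, then $b_j\le b_0^{2^j}$ for all $j$. The pieces form a strong solution on $[0,T]$ with $u(T)=0$, and $\|f\|_{L^\infty}\le b_0$. Take $C=12B+1$. ∎
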